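# Almost every translation flow is simple and prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every stratum of genus at least two, the vertical flow of Masur–Veech almost every translation surface is simple and prime: its ergodic self-joinings are the product measure and graphs of automorphisms, and it has no nontrivial factors. Outside the hyperelliptic components it is also disjoint from its inverse. We prove corresponding results for interval exchanges. In particular, Veech's question on simplicity has a positive answer for every permutation with nondegenerate intersection form.

## 1. Introduction

Let $T$ be an ergodic flow or automorphism of a probability space $(X,\mu)$. It is *simple* (2-fold simple, Veech's property S) if each ergodic self-joining is either $\mu\otimes\mu$ or is carried by the graph of an automorphism commuting with $T$. It is *prime* if its only invariant $\sigma$-algebras are the trivial one and the full one. It is *disjoint from its inverse* if $\mu\otimes\mu$ is its only joining with its time reversal.

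**Previous results.** Veech [V2] introduced simplicity as a route to primality and asked whether almost every interval exchange transformation (IET) is simple. Simple and prime examples are known on null sets of parameters [dJ, FHZ]. Chaika and Eskin [CE] proved that almost every 3-IET is *not* simple, and asked what happens for other permutations and for translation flows. Chaika and Kra [CK] conjectured that almost every 3-IET is prime, and described the case of more intervals as out of reach.

Chaika [C] proved that almost every pair of IETs is disjoint, but this says nothing about the pairs $(T,T^{\pm1})$. Berk, Frączek and de la Rue [BFR] proved that translation flows disjoint from their inverses are *topologically* generic in each non-hyperelliptic component. To my knowledge, none of the three properties was known on a set of positive measure in genus at least two.

**Theorem A.** *Let $\mathcal C$ be a connected component of a stratum of translation surfaces of genus at least two. For Masur–Veech almost every surface in $\mathcal C$, the vertical flow is simple and prime. If $\mathcal C$ is not hyperelliptic, this flow is also disjoint from its inverse.*

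In a hyperelliptic component every vertical flow is isomorphic to its inverse, so the last statement is sharp.

Let $\pi$ be an irreducible permutation of $d$ letters. The IET with length vector $\ell$ translates its $i$-th interval by $(\Omega\ell)_i$, where $\Omega$ is the antisymmetric intersection matrix of $\pi$. Put $H_\pi=\Omega\mathbb R^d=(\ker\Omega)^\perp$. Its dimension is twice the genus. Call $\pi$ hyperelliptic if its suspensions, with marked points forgotten, lie in a hyperelliptic component.

**Theorem B.** *Let $\pi$ have genus at least two.*

1. *If $(1,\dots,1)\in H_\pi$, then almost every IET with permutation $\pi$ is simple and prime.*
2. *If $\pi$ is not hyperelliptic, then almost every IET with permutation $\pi$ is disjoint from its inverse.*

Part 1 applies whenever $\det\Omega\ne0$, for example to $(d,\dots,2,1)$ for all even $d\ge4$. I do not decide simplicity or primality when $(1,\dots,1)\notin H_\pi$, and I do not settle the conjecture on 3-IETs.

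**Method.** We renormalize the joining along with the surface.

- Section 3 classifies families of joinings that are stationary under renormalization. They are mixtures of the diagonal and the product.
- Sections 4 and 5 show that the product does not appear in the renormalization limits of a nontrivial ergodic joining. Typical joined points therefore have the same Rauzy–Veech digit at a set of scales of density one.
- Section 6 shows that such a joining is a graph.

Taking stationary limits over scales is in the spirit of the scenery flows of Furstenberg and Hochman. Other borrowed ideas are credited where they occur.

## 2. Towers and renormalization

Write $e(s)=e^{2\pi is}$. For $v\in\mathbb R^d$, let $|v|$ be its $\ell^1$ norm and $\langle v\rangle$ its $\ell^1$ distance to $\mathbb Z^d$. For a matrix, $\|A\|$ is the sum of the absolute values of its entries. Positive constants $c,C$ may change from line to line.

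Fix $\pi$ of genus at least two and a positive vector $h$ such that

$$h\in H_\pi\qquad\text{or}\qquad h=(1,\dots,1).$$

Let $T_t$ be the special flow on $X=\bigsqcup_i I_i\times[0,h_i)$ over the IET with lengths $\ell$. Scale $\ell$ so that the area measure $\mu$ is a probability. **We keep $h$ fixed and take $\ell$ typical.** In particular the flow is ergodic.

Let $\mathcal E=\{\alpha\in\mathbb R:\alpha h\in\mathbb Z^d\}$. For $\alpha\in\mathcal E$, the function $e(\alpha t)$ of the height $t$ is an eigenfunction. These functions generate a factor $\mathcal R$. It is trivial for almost every $h\in H_\pi$, and it is the circle factor of the suspension when $h=(1,\dots,1)$.

For $\varepsilon=\pm1$, an *$\varepsilon$-joining* is a $T_t\times T_{\varepsilon t}$-invariant measure $\lambda$ with marginals $\mu$. Call it *essential* if $\int f(x)\overline{f'(y)}\,d\lambda\neq0$ for some $f,f'\in L^2$ with $f\perp L^2(\mathcal R)$. The diagonal joining is denoted by $\Delta$.

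### Accelerated induction

Rauzy induction along a path with matrix $A\in SL(d,\mathbb Z)$ replaces $(\ell,h)$ by $(A^{-1}\ell,A^Th)$. It represents the same flow by $d$ new rectangles, called towers.

Fix a path $\mathfrak p_-\mathfrak p_+$, with junction at $\pi$, such that:

- both parts have positive matrices;
- $\mathfrak p_+=\mathfrak p'\mathfrak p''$, where all towers produced by $\mathfrak p'$ start in the same old tower, and the matrix of $\mathfrak p''$ has all entries at least $2$;
- two occurrences of $\mathfrak p_-\mathfrak p_+$ cannot overlap.

Long typical paths have the first two properties. Prolonging the path at both ends gives the third.

Stop the induction at the junction of each occurrence. After conditioning on the finite path before the first stop, we may call that stop level $0$ and regard $h^0$ as fixed. Let $a_n$ be the path from level $n-1$ to level $n$, and $A_n$ its matrix. Thus

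$$\ell^{n-1}=A_n\ell^n,\qquad h^n=A_n^Th^{n-1},\qquad q_n:=|h^n|.$$

We use the following known facts [V1, AF, AGY, Y].

**(R1)** Under a probability equivalent to Lebesgue measure, $(a_n)$ is stationary and ergodic, and $\mathbb E\log\|A_1\|<\infty$. If $E$ depends on $a_{\le n}$ and $F$ on $a_{>n}$, then $\mathbb P(E\cap F)\le C\,\mathbb P(E)\mathbb P(F)$.

**(R2)** Uniformly, $h_i^n\asymp q_n$, $\ell_i^n\asymp1/q_n$, and $2\le q_n/q_{n-1}\le\|A_n\|$. The matrices $A_n$ and $A_n^T$ uniformly contract the Hilbert metric of the positive cone. Also $A_n^T\Omega A_n=\Omega$, and the $A_n$ act on $\ker\Omega$ through a finite group.

**(R3)** The two-sided stationary process $a=(a_n)_{n\in\mathbb Z}$ is realized by zippered rectangles. Almost every $a$ determines a unit-area translation surface $X_a$, with towers of every level $n\in\mathbb Z$, heights in $H_\pi$, and $q_0=1$. The shift corresponds to the renormalization $\operatorname{diag}(q_1,q_1^{-1})$. Up to diagonal scaling, the law of $X_a$ is absolutely continuous with respect to Masur–Veech measure, and the law of $h^0$ is absolutely continuous on $H_\pi$.

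Consequently, almost surely, the period map $H_1(X_a,\mathbb Z)\to\mathbb C$ is injective and the vertical flow is weakly mixing [AF, Theorem B]. If $\pi$ is not hyperelliptic, the underlying Riemann surface is almost surely not hyperelliptic [KZ].

**(R4)** Let $E^{cs}$ be the space of vectors with nonpositive Lyapunov exponent under $(A_1\cdots A_n)^T$. Every fixed affine line in $H_\pi\setminus\{0\}$ almost surely misses $E^{cs}$ [AF, Theorem 5.1], since the second exponent is positive [F]. Positive vectors grow exponentially. Hence every fixed plane in $H_\pi$ containing a positive vector almost surely meets $E^{cs}$ only at $0$.

### Coordinates, digits and offsets

At level $n$, a point $x$ has a tower $i_n(x)$, a base coordinate $b_n(x)\in I^n_{i_n(x)}$, and a height $t_n(x)$. Its *normalized coordinates* are $(q_nb_n,t_n/q_n)$.

Each level-$n$ tower is a stack of full-height strips of level-$(n-1)$ towers. The *digit* $x_n$ records the tower and the strip containing $x$. Let $v(x_n)\in\mathbb Z^d$ count, by type, the strips below that one. Then

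$$t_n=t_{n-1}+h^{n-1}\cdot v(x_n),\qquad b_{n-1}=b_n+\Omega\ell^{n-1}\cdot v(x_n).\tag{1}$$

Knowing $x_{>n}$ is equivalent to knowing $b_n$. In the two-sided setting, knowing $x_{\le n}$ is equivalent to knowing $(i_n,t_n)$.

For a pair $z=(x,y)$, put $z_n=(x_n,y_n)$ and

$$u_n=t_n(y)-\varepsilon t_n(x),\qquad w_n=b_n(y)-\varepsilon b_n(x),\qquad s_n=(i_n(x),i_n(y),u_n).$$

The $\sigma$-algebras $\mathcal G_n=\sigma(s_n,z_{>n})$ decrease. The atom of $\mathcal G_n$ containing $z$ is the maximal orbit segment along which neither point crosses an end of its level-$n$ tower. Its length $L_n$ depends only on $s_n$. Under an $\varepsilon$-joining, the conditional measure on this segment is uniform.

For any measure with marginals $\mu$, the probability that $z$ is within time $\delta q_n$ of an end of its segment is at most $C\delta$. So the segments exhaust almost every orbit, and $\bigcap_n\mathcal G_n$ is trivial for an ergodic joining.

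## 3. Stationary families of joinings

We first treat measures that are also invariant under the horizontal flow $S_t$.

**Lemma 1.** *Let $(X,\omega)$ have genus at least two, weakly mixing vertical flow, and injective period map. Let $\lambda\ne\mu\otimes\mu$ be an $\varepsilon$-joining that is also invariant under $S_t\times S_{\varepsilon t}$. If $\varepsilon=1$, then $\lambda$ charges the diagonal. If $\varepsilon=-1$, then the Riemann surface $X$ is hyperelliptic.*

*Proof.* Give the second factor the translation structure $\varepsilon\omega$. Away from the zeros, $X\times X$ is foliated by the local equations $y-x=\mathrm{const}$. On a product of flat squares, invariance gives

$$\lambda=\int \mathrm{Leb}_{\{y-x=\zeta\}}\,d\nu(\zeta)\tag{2}$$

with $\nu$ locally finite.

*Some leaf has positive measure.* Suppose not. Then the measures $\nu$ have no atoms. For small $r$, the commutator $[S_r,T_r]$ is the identity outside a set $N_r$. This set consists of boundedly many squares of side $r$, each having a zero as its upper right corner. Let $N_r'$ be the corresponding set in the second factor. Applying (2) on fixed larger squares with the same corners gives $\lambda(N_r\times N_r')=o(r^2)$.

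The product of the two commutators preserves $\lambda$. Therefore, in total variation,

$$\|([S_r,T_r]\times\mathrm{Id})_*\lambda-\lambda\|\le2\lambda(N_r\times N_r')=o(r^2).$$

The same bound holds for every conjugate of $[S_r,T_r]$ by a word in the two flows. The commutator $[S_{jr},T_{kr}]$ is a product of $jk$ such conjugates. Letting $r\to0$, we see that $[S_s,T_t]\times\mathrm{Id}$ preserves $\lambda$ for all positive rationals $s,t$.

Thus the two flows commute on the closure of $\{\mathbb E_\lambda[f(y)\mid x]:f\in L^2\}$, which they both preserve. On a joint spectral subspace with bounded spectrum, we have $\|\nabla F\|_2\le C\|F\|_2$. By Rellich's theorem on finitely many rectangles, this subspace is finite-dimensional. By weak mixing it consists of constants. Hence $\lambda=\mu\otimes\mu$, a contradiction.

*Identifying the leaf.* On a leaf of positive measure, $\lambda$ is a constant multiple of area, by (2) and connectedness. So the leaf has finite area.

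Around any point of $X\times X$, take a product of flat or conical discs of small radius $2r$. There the leaves lie in level sets of a holomorphic primitive of $\mathrm{pr}_1^*\omega-\varepsilon\,\mathrm{pr}_2^*\omega$. Each local piece of our leaf that meets the product of the discs of radius $r$ has area at least $\pi r^2$. There are therefore finitely many such pieces, and the closure of the leaf is a compact analytic curve.

Its normalization $Y$ has nonconstant holomorphic maps $p_1,p_2:Y\to X$ with $p_2^*\omega=\varepsilon p_1^*\omega$. Injectivity of periods gives $p_{2*}=\varepsilon p_{1*}$ on $H_1(Y,\mathbb Z)$. Hence $p_2^*\omega'=\varepsilon p_1^*\omega'$ for every holomorphic 1-form $\omega'$ on $X$.

So $p_1$ and $p_2$ agree after composition with the canonical map of $X$. Either $p_2=p_1$, which forces $\varepsilon=1$, or $X$ has a hyperelliptic involution $\iota$ and $p_2=\iota p_1$, which forces $\varepsilon=-1$. ∎

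Let $(\Xi,\theta)$ be an invertible probability-preserving system having the two-sided process $(a_n)$ as a factor. Write $X_\xi$ for the surface associated with $\xi\in\Xi$. A measurable family $\lambda_\xi$ of $\varepsilon$-joinings of $X_\xi$ is *stationary* if renormalization carries $\lambda_\xi$ to $\lambda_{\theta\xi}$.

**Theorem 2.** *Let $\lambda_\xi$ be stationary. Suppose that $\varepsilon=1$ or that $\pi$ is not hyperelliptic. Then almost surely*

$$\lambda_\xi=c(\xi)\Delta+(1-c(\xi))\,\mu\otimes\mu,$$

*where $0\le c(\xi)\le 1$, and $c(\xi)=0$ if $\varepsilon=-1$.*

*Proof.* Ergodic decomposition commutes with renormalization. We may therefore enlarge $\Xi$ by recording an ergodic component, and assume that each $\lambda_\xi$ is ergodic. After restricting to an invariant set, we may also assume $\lambda_\xi\ne\mu\otimes\mu$. By Lemma 1 it suffices to prove horizontal invariance.

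Choose $\xi$, and then choose $z$ with law $\lambda_\xi$. The digit process $(z_n)$ is stationary, jointly with $\xi$. **All entropies below are conditional on $\xi$.** Digits have finite entropy by (R1). Put $\chi=\mathbb E\log q_1>0$ and $z_1^n=(z_1,\dots,z_n)$.

*Step 1: $(z_n)$ has entropy $\chi$.* Each cylinder $x_1^n$ has $\mu$-measure comparable to $1/q_n$. So $(x_n)$ has entropy $\chi$.

Suppose that $(x,y)$ and $(x,T_sy)$ are both generic for $\lambda_\xi$, with $s\ne0$. Since $T_s$ is almost everywhere continuous, $\mathrm{Id}\times T_s$ then preserves $\lambda_\xi$. Since $T_s$ is ergodic, $\lambda_\xi$ is the product, which we excluded. Thus $\xi$, $x$ and $y_{>0}$ determine $y$. By the Abramov–Rokhlin formula, the entropy of $(z_n)$ is $\chi+H(y_0\mid y_{>0},x)=\chi$.

Uniformity on orbit segments gives a Markov property: given $s_0$, the past $z_{\le0}$ and the future $z_{>0}$ are independent. It also shows that the conditional probability of the observed word $z_1^n$, given $s_n$, is $L_0/L_n$. Hence

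$$H(z_1^n\mid s_0)=n\chi,\qquad H(z_1^n\mid s_n)=\mathbb E\log(L_n/L_0)=n\chi.\tag{3}$$

For the last equality, note that $L_n/q_n$ is stationary and $L_n\ge L_0$, and that a coboundary bounded below by an integrable function has mean zero.

*Step 2: $e_n:=H(s_n\mid s_0)$ is $o(n)$.* Given $z_1^n$, the states $s_0$ and $s_n$ determine each other. Subtracting $H(z_1^n\mid s_0,s_n)$ from both identities in (3) gives $e_n=H(s_0\mid s_n)$.

Let $s^{[m]}=(i_0(x),i_0(y),\lfloor u_0/q_{-m}\rfloor)$. By (1), the word $z_{1-m}^0$ determines $s^{[m]}$ up to boundedly many choices. Since $s^{[m]}$ is a function of $s_0$, Step 1 and (3) give

$$H(s^{[m]})\le H(z_{1-m}^0)-H(z_{1-m}^0\mid s_0)+O(1)=o(m).$$

Two values of $u_0$ compatible with the same $s_n$ differ by $h^0\cdot\gamma$, where $\gamma\in\mathbb Z^d$ and $|\gamma|\le Cq_n$. By (R3) and Borel–Cantelli, almost surely

$$\inf_{\gamma\in\mathbb Z^d\setminus\ker\Omega}|\gamma|^{d+1}\,|h^0\cdot\gamma|>0.$$

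Also $q_n=e^{n\chi+o(|n|)}$ as $n\to\pm\infty$. Take $m=(d+2)n$. Outside a set of $\xi$ of probability $o(1)$, the pair $(s_n,s^{[m]})$ determines $s_0$. On that exceptional set the entropy of $s_0$ given $s_n$ is at most $2\log(Cq_n)$. As $n^{-1}\log q_n$ is uniformly integrable, $e_n=o(n)$.

*Step 3: $w_0$ is a function of $(\xi,s_0)$.* We use the entropy argument of Kaimanovich and Vershik [KV]. For fixed $k$, the Markov property gives the conditional mutual information

$$I(z_1^k;s_n\mid s_0)=e_n-e_{n-k}.$$

By Step 2 this tends to zero along a subsequence.

By (1), $u_n-u_0=h^0\cdot\gamma$ and $w_0-w_n=\Omega\ell^0\cdot\gamma$ for one and the same $\gamma\in\mathbb Z^d$. The number $h^0\cdot\gamma$ determines $\gamma$ modulo $\ker\Omega$. So $w_0-w_n$ is a function of $(\xi,s_0,s_n)$, and it converges to $w_0$.

By Pinsker's inequality, $w_0$ is independent of $z_1^k$ given $(\xi,s_0)$. This holds for all $k$. But $w_0$ is a function of $\xi$ and $z_{>0}$, which proves the claim.

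*Step 4: horizontal invariance.* We use the familiar equality case of Jensen's inequality, as in Ledrappier–Young. Let $M_n$ be the length of the interval

$$\{b\in I^n_{i_n(x)}:\varepsilon b+w_n\in I^n_{i_n(y)}\}.$$

By Step 3, the interval at level $0$ is determined by $(\xi,s_0)$. If $b_0(x)$ were uniform on it, the observed word $z_1^n$ would have probability $M_n/M_0$.

The sequence $q_nM_n$ is stationary and $M_n\le M_0$. As in (3),

$$\mathbb E\log(M_0/M_n)=n\chi=H(z_1^n\mid s_0).$$

So the relative entropy of the true law of $z_1^n$ with respect to this model is zero, for every $n$. Hence $b_0(x)$ is uniform given $(\xi,s_0)$. By the Markov property it is also uniform given $(\xi,z_{\le0})$.

By stationarity, at every level $n$ the measure $\lambda_\xi$ is uniform along the $S_t\times S_{\varepsilon t}$-segments inside pairs of towers. As $n\to-\infty$ the towers become arbitrarily wide. This gives horizontal invariance. ∎

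## 4. Fourier transforms along towers

A *tower function* is a bounded function of $(i_k,t_k)$ for some $k$. Tower functions are dense in $L^2$. For $n\ge k$, write $f_i^n(t)$ for the value of $f$ at height $t$ in tower $i$ of level $n$, extended by zero outside $[0,h_i^n)$. Let $\sigma_f$ be the spectral measure of $f$.

The next lemma combines the repulsion from the lattice used by Avila and Forni with a martingale bound on spectral mass.

**Lemma 3.** *For almost every $\ell$ and every $f\perp L^2(\mathcal R)$,*

$$\lim_{\eta\to0}\limsup_{N\to\infty}\frac1N\sum_{n<N}\sigma_f\{\alpha:\langle\alpha h^n\rangle<\eta\}=0.\tag{4}$$

*Proof.* First suppose $h=(1,\dots,1)\notin H_\pi$. Choose an integer vector $\gamma\in\ker\Omega$ with $h^0\cdot\gamma\neq0$. By (R2),

$$\operatorname{dist}(\alpha h^0\cdot\gamma,\mathbb Z)\le C\langle\alpha h^n\rangle\quad\text{for all }n.$$

The IET is weakly mixing [AF, Theorem A], so $\sigma_f$ has no atoms, and (4) follows.

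Now let $h\in H_\pi$. Property (4) passes to absolutely continuous finite measures and to countable sums of finite total mass. By ergodicity, $\sigma_f(\mathcal E)=0$ whenever $f\perp L^2(\mathcal R)$. It therefore suffices to prove (4) almost surely for $\sigma=\sigma_f|_{\mathbb R\setminus\mathcal E}$, where $f$ is the indicator of $\{i_k=i,\ t_k\in U\}$ and $U$ is a rational interval. For these $f$ and $n\geq k$, the functions $f_j^n$ depend only on $a_1,\dots,a_n$.

*A majorant depending only on the past.* Partition $\mathbb R$ into intervals $J$ of length $1/(2q_n)$, with centres $\alpha_J\in\mathbb Z/(2q_n)$. Let $r=\min_ih_i^n$, and let $f_{ij}$ be the concatenation of $f_i^n$ and $f_j^n$. An orbit segment of length $r$ meets at most two consecutive towers. The spectral theorem gives

$$\sigma(J)\le4\Big\|\frac1r\int_0^re(-\alpha_Jt)\,f\circ T_t\,dt\Big\|_2^2\le\Sigma_n(J),$$

where

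$$\Sigma_n(J)=\frac C{q_n}\sum_{i,j}\int_0^{h_i^n}\Big|\frac1r\int_0^re(-\alpha_Jt)f_{ij}(s+t)\,dt\Big|^2ds.$$

This depends only on $a_{\le n}$. Parseval's identity on $[0,2q_n]$ gives $\sum_J\Sigma_n(J)\le C$.

*Expansion.* Fix $\kappa>0$ below all positive Lyapunov exponents, and let $p>0$. There are $m$ and $M$ with the following property. For every plane $\Pi\subset H_\pi$ containing $h^n$, the matrix $B=(A_{n+1}\cdots A_{n+m})^T$ satisfies

$$\|B^{\pm1}\|\le M,\qquad |Bv|\ge e^{\kappa m}|v|\quad(v\in\Pi)\tag{5}$$

with conditional probability at least $1-p$, given $a_{\le n}$.

Indeed, by (R2) these planes lie in a compact family of planes containing positive vectors. If $\Pi_m\to\Pi$ in this family, then (R4) and Oseledets' theorem give the expansion on $\Pi_m$ for all large $m$, almost surely. So its probability tends to one uniformly over the family. Use (R1) to condition, and then choose $M$.

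Fix $\eta_0<1/4$ so small that integer points within $\eta_0$ of the rational subspace $H_\pi$ lie in it. At most one integer point is within $\eta_0$ of the segment $Jh^n$. Choose a plane $\Pi_J\subset H_\pi$, depending only on $a_{\le n}$, that contains $h^n$ and this point if there is one. Call $n$ *bad* for $J$, and for each $\alpha\in J$, if (5) fails for $\Pi_J$.

The variables $\sum_J\Sigma_n(J)\mathbf 1[n\text{ bad for }J]$ are bounded and depend only on $a_{\le n+m}$. Their conditional means given $a_{\le n}$ are at most $Cp$. The strong law for martingale differences, applied in each residue class modulo $m$, gives almost surely

$$\limsup_N\frac1N\sum_{n<N}\sigma\{\alpha:n\text{ is bad for }\alpha\}\le Cp.\tag{6}$$

*Drift.* For $\alpha\notin\mathcal E$ put

$$V_n=\log^+\frac{\eta_0}{M^2\langle\alpha h^n\rangle}<\infty.$$

Suppose $n$ is not bad. If $\langle\alpha h^n\rangle>\eta_0/M$, then $V_{n+m}=0$. Otherwise, apply (5) to the difference between $\alpha h^n$ and its nearest integer point. Its image has norm at most $\eta_0$, so $\langle\alpha h^{n+m}\rangle\ge e^{\kappa m}\langle\alpha h^n\rangle$. In both cases $V_{n+m}\le(V_n-\kappa m)^+$.

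For every $n$ we have $V_{n+m}\le V_n+\log\|B^{-1}\|$. Consequently

$$\kappa m\,\mathbf 1[V_n\ge\kappa m]\le V_n-V_{n+m}+C\,\mathbf 1[n\text{ bad}]\sum_{j=n+1}^{n+m}\log\|A_j\|.$$

Sum over $n<N$, divide by $\kappa mN$, and integrate against $\sigma$. The telescoping term can be truncated at $1$, and it disappears by dominated convergence. By (6) and the ergodic theorem, the left side of (4) for $\sigma$ is at most

$$C\big(Dp+\mathbb E(\log\|A_1\|-D)^+\big)$$

for every $D>0$, with $C$ independent of $p$ and $D$. Let $p\to0$ along a sequence, and then let $D\to\infty$. ∎

From now on, $\ell$ satisfies Lemma 3 and is generic for $(a_n)$ and for the averages of $\log\|A_n\|$. For a tower function $f$ define

$$\rho_n(\alpha)=\max_i|\widehat{f_i^n}(\alpha)|/h_i^n.$$

A sum over $|J|=r$ runs over the intervals $[jr,(j+1)r)$, $j\in\mathbb Z$.

**Lemma 4.** *Let $f\perp L^2(\mathcal R)$ be a tower function with $|f|\le1$. For each $\delta>0$ there is $R$ such that*

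$$\sum_{|J|=R/q_n}\sup_J\rho_n^2\le\delta$$

*for all $n$ outside a set of upper density at most $\delta$.*

*Proof.* We begin with three estimates. The first is a quantitative Veech criterion in the style of Bufetov and Solomyak [BS]:

$$\rho_{n+1}(\alpha)\le\Big(1-\frac{c\langle\alpha h^n\rangle^2}{\|A_{n+1}\|}\Big)\rho_n(\alpha).\tag{7}$$

To prove it, write $\widehat{f_j^{n+1}}$ as a sum over strips. Each term is some $\widehat{f_i^n}$ times a phase. Let $A'$ be the matrix of $\mathfrak p'$. It is unimodular, so some coordinate $r$ of $A'^Th^n$ satisfies $\operatorname{dist}(\alpha r,\mathbb Z)\ge c\langle\alpha h^n\rangle$. By the choice of $\mathfrak p_+$, every level-$(n+1)$ tower contains two strips of the same type whose bases differ in height by $r$. Combine those two terms, using $|1+e(\alpha r)|\le2-c\langle\alpha h^n\rangle^2$, and bound the others trivially. With (R2) this gives (7).

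Second, let $d\sigma_n=\sum_i\ell_i^n|\widehat{f_i^n}|^2d\alpha$, a measure of mass at most one. Its Fourier transform is the correlation of $f$ computed inside the towers. Thus

$$|\hat\sigma_n(t)-\hat\sigma_f(t)|\le C|t|/q_n.\tag{8}$$

Third, if $U$ is a union of grid intervals of length $1/q_n$, then

$$\sum_{J\subset U,\ |J|=1/q_n}\sup_J\rho_n^2\le C\sigma_n(U)^{1/2}.\tag{9}$$

Indeed, $P=\widehat{f_i^n}$ satisfies $\sup_J|P|^2\le q_n\int_J|P|^2+2\int_J|PP'|$. Moreover $\int_U|P|^2\le Cq_n\sigma_n(U)$ and $\|P'\|_2\le2\pi q_n^{3/2}$. Cauchy–Schwarz gives (9).

Now take $\eta$ small and $K$ large. Let $U_n$ be the union of the grid intervals of length $1/q_n$ that contain some $\alpha$ with $\langle\alpha h^k\rangle<\eta$ for at least half of the $k\in[n-K,n)$.

Choose a trigonometric polynomial $0\le\psi\le2$ on $\mathbb R^d/\mathbb Z^d$ that is at least $1$ on the $2\eta$-ball and at most $\eta$ outside the $3\eta$-ball. We have $q_k/q_n\le2^{k-n}$. So, for $K$ large, the average of $\psi(\alpha h^k)$ over $k\in[n-K,n)$ is at least $1/3$ on $U_n$. By (8),

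$$\sigma_n(U_n)\le3\eta+\frac6K\sum_{k=n-K}^{n-1}\sigma_f\{\langle\alpha h^k\rangle<3\eta\}+\frac{C_\psi}K.$$

By Lemma 3, the upper Cesàro mean of this is arbitrarily small when $\eta$ is small and then $K$ is large. By (9), $U_n$ contributes at most $\delta/2$ to our sum, outside a set of $n$ of upper density $\delta/3$.

Choose $M$, independently of $K$, so that at least three quarters of the $k\in[n-K,n)$ have $\|A_{k+1}\|\le M$, outside a set of $n$ of upper density $\delta/3$. For such $n$ and for $\alpha\notin U_n$, (7) gives

$$\rho_n(\alpha)\le(1-c\eta^2/M)^{K/4}\rho_{n-K}(\alpha).$$

Finally choose $R$ so that $q_n/q_{n-K}\le R$ outside upper density $\delta/3$. Then each grid interval of length $1/q_{n-K}$ meets at most two of length $R/q_n$. By (9) at level $n-K$, the complement of $U_n$ contributes at most $C(1-c\eta^2/M)^{K/2}$. This is below $\delta/2$ for $K$ large. ∎

## 5. Joined points agree at almost all scales

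**Proposition 5.** *If $\pi$ is not hyperelliptic, there is no essential ergodic $(-1)$-joining. For any $\pi$, if $\lambda$ is an essential ergodic $1$-joining, then $\{n:x_n\ne y_n\}$ has density zero for $\lambda$-almost every $(x,y)$.*

*Proof.* Let $\lambda$ be an essential ergodic $\varepsilon$-joining, where $\varepsilon=1$ or $\pi$ is not hyperelliptic. There are tower functions $f,f'$, bounded by $1$, such that $f\perp L^2(\mathcal R)$ and

$$\beta=\int f(x)\overline{f'(y)}\,d\lambda\ne0.$$

To obtain them, approximate, subtract $\mathbb E[f\mid\mathcal R]$, and rescale. By the reverse martingale theorem,

$$G_n:=\mathbb E_\lambda[f(x)\overline{f'(y)}\mid\mathcal G_n]\longrightarrow\beta\quad\text{almost surely.}\tag{10}$$

*Step 1: a Lipschitz majorant for correlations.* Fix a small $\delta>0$, and take $R$ from Lemma 4 applied with $\delta^4$. Put $F_i(t)=f_i^n(q_nt)$ and $F'_j(t)=f'^{\,n}_j(q_nt)$. Define

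$$W_n(i,j,u)=\sum_{|J|=R}\Big|\int_J\widehat{F_i}(\alpha)\,\overline{\widehat{F'_j}(\varepsilon\alpha)}\,e(-\varepsilon\alpha u)\,d\alpha\Big|.$$

The function $G_n$ is an average over an orbit segment. Plancherel's theorem therefore gives

$$W_n(i_n(x),i_n(y),u_n/q_n)\ge|G_n|L_n/q_n.\tag{11}$$

We have $0\le W_n\le1$. Factoring a phase out of each integral shows that $W_n$ is $2\pi R$-Lipschitz in $u$. By Plancherel and Cauchy–Schwarz,

$$\|W_n(i,j,\cdot)\|_2\le\Big(\sum_{|J|=R}\sup_J|\widehat{F_i}|^2\Big)^{1/2}\le\delta^2\tag{12}$$

outside a set of $n$ of upper density at most $\delta$. For these exceptional $n$, redefine $W_n=0$. Then (12) always holds, and (11) holds for nonexceptional $n$. The functions $W_n$ do not depend on $z$, and they range in a compact set for locally uniform convergence.

*Step 2: stationary limits.* For a fixed $z$, record at each time $n$ the following data: $a_n$, $W_n$, $q_n\ell^n$, $h^n/q_n$, the digits $z_n$, and the normalized coordinates of $x$ and $y$. The empirical measures of the shifts of this sequence are tight, because $(a_n)$ is generic.

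Any limit is a stationary process, which we take to be two-sided. The recursions of Section 2 pass to the limit. So the limit describes a pair of points of $X_a$, where $a$ has the law in (R3). Put $\xi=(a_n,W_n)_{n\in\mathbb Z}$, and let $\lambda_\xi$ be the conditional law of this pair.

We claim that for $\lambda$-almost every $z$, every limit gives a stationary family of $\varepsilon$-joinings. This is a version of Breiman's law of large numbers. We use that bounded random variables with exponentially decaying covariances obey the strong law. We apply this to countably many test functions, each multiplied by bounded continuous functions of finitely many coordinates of $\xi$, taken from a countable determining family. These multipliers do not depend on $z$.

For the marginals, the digits of $x$ form a Markov chain under $\mu$. The matrix $A_n$ begins with a fixed positive matrix, so

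$$\mu(i_{n-1}=i\mid i_n=j)=(A_n)_{ij}h_i^{n-1}/h_j^n\ge c.$$

Covariances of cylinder functions therefore decay exponentially. The strong law shows that the first marginal of $\lambda_\xi$ gives each cylinder its area. The same holds for the second marginal.

For invariance, work on one pair of towers in normalized coordinates, with heights $t\in[0,h_i]$ and $t'\in[0,h_j]$. Consider the test functions

$$\varphi=(\partial_t+\varepsilon\partial_{t'})\big(t(h_i-t)\,t'(h_j-t')\,Q\big),$$

where $Q$ is a polynomial with rational coefficients in the four coordinates. Let $\varphi_n(z)$ be the value at level $n$. Uniformity on orbit segments gives $\mathbb E_\lambda[\varphi_n\mid\mathcal G_n]=0$. For $k<n$, the function $\varphi_n$ varies by $O(q_k/q_n)$ on each atom of $\mathcal G_k$. Hence $|\mathbb E_\lambda\varphi_k\varphi_n|\le C2^{k-n}$.

The strong law gives $\int\varphi\,d\lambda_\xi=0$ for all these $\varphi$. So $\lambda_\xi$ is locally flow-invariant inside pairs of level-$0$ towers. By stationarity the same is true at every level $n$. Letting $n\to\infty$ proves the claim.

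*Step 3: the product part is small.* By Theorem 2, $\lambda_\xi=c(\xi)\Delta+(1-c(\xi))\mu\otimes\mu$. By (10) and (11), the closed event

$$W_0(s_0)\ge|\beta|L_0/2$$

has probability at least $1-\delta$ in the limit process.

Under $\mu\otimes\mu$, the offset $u_0$ has bounded density, and $L_0\le\delta$ has probability at most $C\delta$. By (12), the event has product measure at most $C\delta+C\delta^2/|\beta|^2$. This is below $1/2$ for small $\delta$. Therefore

$$\mathbb E(1-c(\xi))\le2\delta.$$

For $\varepsilon=-1$ this contradicts $c(\xi)=0$. For $\varepsilon=1$, every limit gives the event $x_0\ne y_0$ probability at most $2\delta$. So the disagreements have upper density at most $2\delta$. Let $\delta\to0$ along a sequence. ∎

## 6. From agreement to graphs

In this section $h\in H_\pi$ and $\varepsilon=1$. The next lemma is a counting argument of Erdős–Kahane type.

Given $\delta>0$, call $n$ *$r$-exceptional* if there are $N\ge n+r$ and $\gamma_n,\dots,\gamma_N\in\mathbb Z^d$ such that:

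- $\gamma_N\in\ker\Omega$, and $\gamma_k\notin\ker\Omega$ for $n\le k<N$;
- $|h^k\cdot\gamma_k|\le2q_k$ for all $k$;
- the jumps $j_k=\gamma_{k-1}-A_k\gamma_k$ satisfy $\sum_{k=n+1}^N\log(1+|j_k|)\le\delta(N-n)$.

**Lemma 6.** *There is $\delta>0$ such that, for almost every $\ell$, the upper density of $r$-exceptional integers tends to zero as $r\to\infty$.*

*Proof.* Let $|\gamma|_*$ be the norm of $v\mapsto v\cdot\gamma$ on $H_\pi$. Since $H_\pi$ is rational, $|\gamma|_*\ge c$ for $\gamma\in\mathbb Z^d\setminus\ker\Omega$.

For a block $(k-m,k]$, let $\tilde h_k$ be the unit vector in the direction of $(A_{k-m+1}\cdots A_k)^Th^0$. It depends only on the symbols in the block. By (R2), its distance from $h^k/q_k$ tends to zero uniformly as $m\to\infty$.

If all jumps in the block vanish, then $\gamma_k\notin\ker\Omega$ and

$$|h^k\cdot\gamma_k|=|h^{k-m}\cdot\gamma_{k-m}|\le2^{1-m}q_k.$$

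Thus, for some deterministic sequence $\eta_m\to0$,

$$\gamma_k\notin\ker\Omega\quad\text{and}\quad|\tilde h_k\cdot\gamma_k|\le\eta_m|\gamma_k|_*.\tag{13}$$

As $m\to\infty$, the law of $\tilde h_k$ converges to the law of the height vector in (R3). That law gives no mass to linear hyperplanes of $H_\pi$. By compactness, the probability of (13) for a fixed vector $\gamma_k$ tends to zero, uniformly in that vector. By (R1) we can fix $m$ so that this probability is at most $e^{-1}$ even conditionally on $a_{>k}$.

Fix $n$, $L=N-n$, and a sequence of jumps satisfying the third condition. Modulo $\ker\Omega$, each $\gamma_k$ is then a function of $a_{k+1},\dots,a_N$. At most $2\delta L$ jumps are nonzero, so there are at least $L/m-1-2\delta L$ disjoint blocks without jumps. Revealing the symbols in decreasing order, we see that (13) holds on all these blocks with probability at most $e^{1+2\delta L-L/m}$.

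For any $s>d$, the number of admissible jump sequences is at most

$$e^{s\delta L}\Big(\sum_{j\in\mathbb Z^d}(1+|j|)^{-s}\Big)^L.$$

Take $s$ large and then $\delta$ small. The union of the above events over all jump sequences then has probability at most $Ce^{-L/(2m)}$.

These unions are stationary in $n$. Summing over $L\ge r$ and applying the ergodic theorem proves the lemma. ∎

Assume from now on that $\ell$ also satisfies Lemma 6. Let $\tau_n(x,y)=(w_n,u_n)\in\mathbb R^2$ be the difference of the level-$n$ coordinates of $y$ and $x$.

**Proposition 7.** *For every essential ergodic $1$-joining $\lambda$,*

$$\frac1N\sum_{n<N}\max_{\tau\in\mathbb R^2}\lambda\{\tau_n=\tau\}\longrightarrow1.$$

*Proof.* Put $c_k(z)=\mathbf 1[x_k\ne y_k]\log(1+2\|A_k\|)$. By Proposition 5 and the integrability in (R1), the Cesàro means of $c_k(z)$ tend to zero almost surely.

Fix $r$, and put $\delta'=\min(\delta/2,1/(2r))$. Define

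$$\Gamma_n=\Big\{z:\sum_{k=n+1}^{n+L}c_k(z)\le\delta'L\ \text{ for all }L\ge1\Big\}.$$

For almost every $z$, the set $\{n:z\notin\Gamma_n\}$ has density zero. Indeed, for large $N$ and $n\le N$, a violation must have $L\le N$. The maximal inequality bounds the number of such $n$ by $(C/\delta')\sum_{k\le2N}c_k(z)=o(N)$. Hence $\lambda(\Gamma_n)\to1$ in Cesàro mean.

By Lemma 6 it now suffices to show that $\tau_n$ is almost everywhere constant on $\Gamma_n$ whenever $n$ is not $r$-exceptional.

Let $z=(x,y)$ and $z'=(x',y')$ lie in $\Gamma_n$ and in the same atom of some $\mathcal G_N$, with $N>n$. Let $v_k(x)$ count, by type, the level-$k$ strips below $x$ in its level-$N$ tower. Put

$$\gamma_k=v_k(y)-v_k(x)-v_k(y')+v_k(x').$$

Then $\gamma_N=0$, and (1) gives

$$u_k(z')-u_k(z)=h^k\cdot\gamma_k,\qquad w_k(z)-w_k(z')=\Omega\ell^k\cdot\gamma_k.\tag{14}$$

In particular $|h^k\cdot\gamma_k|\le2q_k$. The jumps are

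$$j_k=v(y_k)-v(x_k)-v(y'_k)+v(x'_k),$$

so $\log(1+|j_k|)\le c_k(z)+c_k(z')$. Nonzero values of $c_k$ exceed $1$, so $j_k=0$ for $n<k\le n+r$.

Let $N'\ge n$ be least with $\gamma_{N'}\in\ker\Omega$. If $N'>n$, then $j_{N'}\ne0$, so $N'>n+r$ and $n$ is $r$-exceptional. Therefore $\gamma_n\in\ker\Omega$. Both $h^n$ and $\Omega\ell^n$ lie in $H_\pi$, so (14) gives $\tau_n(z)=\tau_n(z')$.

The atoms of the $\mathcal G_N$ exhaust almost every orbit. Thus $\tau_n|_{\Gamma_n}$ is constant along orbits, and by ergodicity it is almost everywhere constant. ∎

## 7. Proofs of Theorems A and B

**Proposition 8.** *Let $h\in H_\pi$. For almost every $\ell$, every essential ergodic self-joining is the graph of an automorphism, and the only factor strictly containing $\mathcal R$ is the full $\sigma$-algebra.*

*Proof.* On a set $\{\tau_n=\tau\}$, each of $x$ and $y$ determines the other. By Proposition 7, such sets have $\lambda$-measure arbitrarily close to one. So both disintegrations of $\lambda$ consist of point masses. This proves the first claim.

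Let $\mathcal F\supsetneq\mathcal R$ be a factor, and let $\Lambda$ be the relatively independent self-joining over $\mathcal F$. Choose a nonzero $\mathcal F$-measurable $f\perp L^2(\mathcal R)$. Since $f(x)=f(y)$ holds $\Lambda$-almost surely, almost every ergodic component of $\Lambda$ is essential, and hence is a graph.

Choose independently a point $x$ with law $\mu$ and two ergodic components $\lambda,\lambda'$ of $\Lambda$. Let $y,y'$ be the images of $x$ under the corresponding automorphisms. Given $x$, the points $y$ and $y'$ are independent samples from the conditional measure on its $\mathcal F$-fibre. So $(x,y)$, $(x,y')$ and $(y,y')$ all have law $\Lambda$. Moreover,

$$\tau_n(y,y')=\tau_n(x,y')-\tau_n(x,y).\tag{15}$$

By Proposition 7 and dominated convergence, there is a subsequence of $n$ along which, with probability tending to one, $\tau_n(x,y)$ equals a function of $\lambda$ alone. The same holds for $\tau_n(x,y')$ and $\lambda'$. The two terms on the right of (15) are therefore asymptotically independent, in total variation.

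Let $\nu_n$ be the law of $\tau_n$ under $\Lambda$. Along the subsequence, (15) gives

$$\sup_{\mathbb R^2}\big|\hat\nu_n-|\hat\nu_n|^2\big|\longrightarrow0.$$

So $\hat\nu_n$ takes its values near $\{0,1\}$. It is continuous and equals $1$ at the origin, so it tends to $1$ uniformly. Averaging over large balls gives $\nu_n\{0\}\to1$.

But $\tau_n(x,y)=0$ means $x=y$. Hence $\Lambda=\Delta$, and $\mathcal F$ is the full $\sigma$-algebra. ∎

**Proof of Theorem A.** Almost every surface in $\mathcal C$ has a zippered-rectangle representation, with $\pi$ in a finite set. In these coordinates, the Masur–Veech measure class projects to the Lebesgue class in $(\ell,h)\in\mathbb R^d_+\times H_\pi$. The conditions imposed on $\ell$ above are countably many Borel conditions on $(\ell,h)$. By Fubini's theorem, Propositions 5 and 8 hold for almost every surface.

For almost every $h$, the factor $\mathcal R$ is trivial. Then a joining is essential exactly when it is not the product. Proposition 8 gives simplicity and primality. Proposition 5 and ergodic decomposition give disjointness from the inverse. ∎

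**Proof of Theorem B.** Take $h=(1,\dots,1)$, and let $T$ be the IET. An ergodic joining of $T$ with $T^\varepsilon$ suspends to an ergodic $\varepsilon$-joining of the flow. To construct it, give the two points heights $(t,t)$ if $\varepsilon=1$ and $(t,1-t)$ if $\varepsilon=-1$, with $t$ uniform and independent. If the original joining is not the product, its suspension is essential.

Proposition 5 now gives part 2. If $h\in H_\pi$, Proposition 8 shows that the suspension of a non-product ergodic self-joining is a graph, so the joining itself is a graph. Finally, a nontrivial factor of $T$ suspends to a factor strictly containing $\mathcal R$. By Proposition 8 it is the whole system. This proves part 1. ∎
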